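\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{maintheorem}[lemma]{Main Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sfd}{\mathsf d}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\MCP}{\mathsf{MCP}}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Ent}{Ent}

\title{The Monge Problem for the Distance Cost\\ under the Curvature-Dimension Condition}
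\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monge's original problem asks for a map which carries one probability measure onto another and minimizes the average distance travelled. We prove that it has a solution under synthetic lower Ricci curvature bounds, with no restriction on the branching of geodesics. On a $\CD(K,N)$ or $\MCP(K,N)$ space with $N<\infty$, an optimal map exists whenever the source is absolutely continuous. On a $\CD(K,\infty)$ space, an invertible optimal map exists whenever both measures are absolutely continuous, and the assumption on the target cannot be dropped. The analogous statement for the quadratic cost is known to be false. The proof does not decompose the space into transport rays. It builds the map one binary digit at a time, using two interpolation estimates which are insensitive to branching.
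\end{abstract}

\section{Introduction}

The Curvature-Dimension condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St1,St2}, and the weaker Measure Contraction Property $\MCP(K,N)$ \cite{Oh,St2}, express a lower Ricci curvature bound on a metric-measure space $(X,\sfd,\mm)$ through $L^2$-Optimal-Transport. Many of their finest consequences have come from $L^1$-Optimal-Transport instead. These include the sharp isoperimetric inequalities of Cavalletti--Mondino \cite{CMo1} and the globalization theorem of Cavalletti--Milman \cite{CMi}. Both works assume that the space is essentially non-branching, and \cite{CMi} closes by asking, among other things, what becomes of its $L^1$ condition without this assumption.

The first question of $L^1$ theory is Monge's. Given probability measures $\mu_0,\mu_1$ with finite first moments, is there a Borel map $T$ with
\begin{equation}\label{eq:monge}
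T_\sharp\mu_0=\mu_1 \qquad\text{and}\qquad \int \sfd(x,T(x))\,\mu_0(dx)=W_1(\mu_0,\mu_1)\;?
\end{equation}

Already in $\R^n$ with $\mu_0$ absolutely continuous, this has a long history. Sudakov's solution \cite{Su} contained a gap. The Euclidean norm was treated by Evans--Gangbo \cite{EG}, Caffarelli--Feldman--McCann \cite{CFM} and Trudinger--Wang \cite{TW}, and crystalline norms by Ambrosio--Kirchheim--Pratelli \cite{AKP}. Arbitrary norms were finally treated by Champion--De Pascale \cite{CDP}; see also Bianchini--Daneri \cite{BD}.

On curved spaces, \eqref{eq:monge} was solved by Feldman--McCann \cite{FM} for Riemannian manifolds, by Bianchini--Cavalletti \cite{BC} for non-branching $\MCP(K,N)$ spaces, and by Cavalletti \cite{Ca2} for $\RCD^*(K,N)$ spaces with $N<\infty$. The last argument extends to essentially non-branching $\MCP(K,N)$ spaces, see \cite{CMo2} and \cite[Section 7]{CMi}. In infinite dimensions, Cavalletti \cite{Ca1} treated the Cameron--Martin distance on Wiener space.

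\subsection{Transport rays and branching}

The metric results above follow Sudakov's scheme. One partitions the space into transport rays, shows that the conditional measures of $\mu_0$ have no atoms, and solves a one-dimensional problem on each ray. When geodesics branch, the rays need not form a partition. For norms on $\R^n$ this is overcome using the linear structure. Nothing comparable is available on a general $\CD(K,N)$ space, which is not even known to be rectifiable (see \cite{MMR,Li} for recent progress).

Branching also produces real pathologies. Rajala \cite{Ra2} showed that it destroys the local-to-global property. For the quadratic cost, optimal maps exist under various assumptions restricting branching or strengthening the convexity of the entropy \cite{Gi,RS,CMo2,Ke,Sc}. In general they do not: Magnabosco \cite{Ma} constructed a $\CD(0,\infty)$ space and two absolutely continuous measures on it admitting no optimal map. We show that this never happens for the distance cost.

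\subsection{Main result}

In finite dimensions we need only a local and qualitative form of measure contraction. We call $z$ a \emph{$t$-intermediate point} of $x,y$ if $\sfd(x,z)=t\,\sfd(x,y)$ and $\sfd(z,y)=(1-t)\sfd(x,y)$. Let $Z_t(A,y)$ be the set of all such points as $x$ ranges over $A$.

\begin{definition}\label{def:nd}
A metric-measure space is \emph{locally non-degenerate} if it is proper and geodesic, and every point has a neighborhood $U$ and constants $c,t_0\in(0,1)$ so that:
\begin{equation}\label{eq:nd}
\mm(Z_t(A,y))\ge c\,\mm(A)\qquad\text{for all compact } A\subset U,\ y\in U,\ t\in(0,t_0).
\end{equation}
\end{definition}

This is a weak version of conditions used by Cavalletti--Huesmann \cite{CH} and Kell \cite{Ke}. For $N<\infty$ it holds on every $\MCP(K,N)$ space and every $\CD(K,N)$ space. It also holds on every proper geodesic $\CD_{loc}(K,N)$ space, including those of \cite{Ra2} (see Subsection \ref{sub:curv}).

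\begin{maintheorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be a metric-measure space, and let $\mu_0,\mu_1$ be probability measures on $X$ with finite first moments. Assume one of the following:
\begin{enumerate}
\item $(X,\sfd,\mm)$ is locally non-degenerate and $\mu_0\ll\mm$.
\item $(X,\sfd,\mm)$ verifies $\CD(K,\infty)$ for some $K\in\R$, and $\mu_0,\mu_1\ll\mm$.
\end{enumerate}
Then there is a Borel map $T:X\to X$ satisfying \eqref{eq:monge}. If both measures are absolutely continuous, $T$ may be chosen injective on a set of full $\mu_0$-measure.
\end{maintheorem}

Case (1) contains both the Champion--De Pascale theorem and the finite-dimensional results on curved spaces quoted above. To our knowledge, case (2) is new even for $\RCD(K,\infty)$ spaces. It applies to the norm of any separable Banach space with a Gaussian reference measure (Corollary \ref{cor:gauss}), and it fails for singular $\mu_1$ (Proposition \ref{prop:sharp}).

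\subsection{Main new ingredients of proof}

\begin{enumerate}
\item \emph{Binary splitting} (Section \ref{sec:split}). Given a Borel set $B$, we cut the source into two disjoint sets, one sent optimally to $B$ and the other to its complement. Repeating this for countably many $B$ determines a map. Each cut is exact, so no estimate has to survive the iteration.

The cut maximizes a linear functional over a weak-$*$ compact set of densities, in the spirit of Lindenstrauss' proof of Lyapunov's theorem \cite{Lin}. The geometry enters through one fact: mass which starts to move out of a set of positive measure can be made to meet that set again. Arguments using such overlaps appear in \cite{CDP,BC,Gi,CH}.

\item \emph{Contraction towards an arbitrary measure} (Section \ref{sec:finite}). The bound \eqref{eq:nd} concerns transport to a single point. In \cite{CMo2,Ke} it is extended to general targets because, in the absence of branching, the contractions towards different points do not overlap. We let them overlap, and weight them by the entropic regularization of the transport problem (see \cite{Le}). The triangle inequality then shows that the weights arriving at any point add up to at most one.

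\item \emph{An entropy bootstrap} (Section \ref{sec:infinite}). An $L^1$-optimal plan whose rays all have the same length is $L^2$-optimal, cf.\ \cite{Ca2}, so $\CD(K,\infty)$ applies to it. Sorting a general plan into $n$ groups by length costs $\log n$ in entropy. We remove this loss by cutting a segment of fixed length out of each ray at a random position, and re-interpolating these segments. Up to an additive constant this halves the entropy, while the error in optimality grows only by a constant factor.
\end{enumerate}

\part{Splitting Theory of Optimal Transport}

\section{Preliminaries}

A metric-measure space $(X,\sfd,\mm)$ is a complete separable metric space with a Borel measure of full support which is finite on bounded sets. All other measures are finite, non-negative and Borel. We often describe couplings as joint laws of random variables.

\subsection{Curvature conditions}\label{sub:curv}

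Write $\Ent(\rho\,\mm)=\int\rho\log\rho\,d\mm$. The space verifies $\CD(K,\infty)$ if any two probability measures with finite second moments and finite entropy are joined by a $W_2$-geodesic $(\mu_t)$ with:
\begin{equation}\label{eq:cd}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\frac K2\,t(1-t)W_2^2(\mu_0,\mu_1)\qquad\forall t\in[0,1].
\end{equation}
In that case $\int e^{-\kappa\sfd^2(o,\cdot)}d\mm<\infty$ for some $o\in X$ and $\kappa>0$ \cite[Theorem 4.24]{St1}. Every $W_2$-geodesic consists of the time marginals of a random constant speed geodesic whose end-points are optimally coupled \cite{Lis}.

When $N<\infty$, $\MCP(K,N)$ and $\CD(K,N)$ spaces are proper and geodesic \cite{Oh,St2}. The definition of $\MCP(K,N)$ gives, with the usual distortion coefficients:
\[
\mm(Z_t(A,y))\ge \mm(A)\,\inf_{x\in A}\tau^{(1-t)}_{K,N}(\sfd(x,y))^N .
\]
This implies \eqref{eq:nd}. Under $\CD(K,N)$ or $\CD_{loc}(K,N)$ the same bound holds locally: apply the Brunn--Minkowski inequality to $A$ and a closed ball around $y$, and let the radius tend to $0$.

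\subsection{The transport order}

Given a $1$-Lipschitz function $u:X\to\R$, write:
\[
x\succeq y\iff u(x)-u(y)=\sfd(x,y).
\]
This is a partial order with closed graph. If $x\succeq y$, then every intermediate point $z$ of $x,y$ satisfies $x\succeq z\succeq y$.

For measures of equal mass, write $\alpha\succeq\beta$ if they have a coupling concentrated on $\{x\succeq y\}$. This relation is preserved by sums. It is transitive by the gluing lemma, and closed under weak convergence by Prokhorov's theorem.

Let $\mu_0,\mu_1$ have finite first moments. By Kantorovich--Rubinstein duality \cite[Chapter 5]{Vi}, there is a $u$ for which $\mu_0\succeq\mu_1$. For any such $u$, a coupling is $W_1$-optimal if and only if it is concentrated on $\{x\succeq y\}$.

\section{Binary splitting}\label{sec:split}

In this section, $\T$ denotes either the class of all measures on $X$ or the class of absolutely continuous ones.

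\begin{definition}[Return property]\label{def:return}
The space has the \emph{return property} relative to $\T$ if the following holds for every $1$-Lipschitz $u$. Let $\pi\ne0$ be concentrated on $\{x\succeq y,\ x\ne y\}$, with marginals $\alpha\ll\mm$ and $\beta\in\T$. Then there is a measure $\vartheta$ concentrated on $\{(x,z,y):x\succeq z\succeq y\}$ so that:
\begin{enumerate}
\item its $x$-marginal is $\alpha$ and its $y$-marginal is $\beta$;
\item the $z$-marginal of $\vartheta|_{\{z\ne x\}}$ is not singular with respect to $\alpha$.
\end{enumerate}
\end{definition}

\subsection{One digit}

\begin{lemma}[Splitting]\label{lem:split}
Assume the return property relative to $\T$. Let $\alpha\succeq\beta$ with $\alpha\ll\mm$ and $\beta\in\T$. Then for every Borel set $B$ there is a Borel set $A$ so that:
\[
\alpha|_A\succeq\beta|_B\qquad\text{and}\qquad\alpha|_{A^c}\succeq\beta|_{B^c}.
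\]
\end{lemma}

\begin{proof}
Consider:
\[
\mathcal K:=\{f\in L^\infty(\alpha)\;;\;0\le f\le1,\ \ f\alpha\succeq\beta|_B,\ \ (1-f)\alpha\succeq\beta|_{B^c}\}.
\]
Restricting an ordered coupling of $\alpha,\beta$ to $X\times B$ and to $X\times B^c$ shows that $\mathcal K\neq\emptyset$. Weak-$*$ convergence of $f_n$ implies weak convergence of $f_n\alpha$, so $\mathcal K$ is weak-$*$ sequentially compact. Set $v:=\arctan u$, and let $f\in\mathcal K$ maximize:
\[
J(f):=\int f\,v\,(1_B-1_{B^c})\,d\alpha .
\]
It suffices to show that $D:=\{0<f<1\}$ is $\alpha$-null, and then take $A:=\{f=1\}$. Exchanging $(f,B)$ with $(1-f,B^c)$ changes $J$ only by an additive constant, so it is enough to prove that $\alpha(D\cap B)=0$.

Suppose otherwise. Let $\hat\pi$ be an ordered coupling of $(1-f)\alpha$ and $\beta|_{B^c}$, and let $\pi\neq 0$ be its restriction to $(D\cap B)\times X$. It is concentrated on $B\times B^c$, and so gives no mass to the diagonal. Let $\vartheta$ be given by the return property for $\pi$.

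The first marginal of $\pi$ is $(1-f)\alpha|_{D\cap B}$, which has the same null sets as $f\alpha|_{D\cap B}$. Multiplying $\vartheta|_{\{z\ne x\}}$ by a suitable $[0,1]$-valued function of $z$, we therefore obtain a non-zero $\vartheta'\le\vartheta|_{\{z\ne x\}}$ whose $x$-marginal $\xi$ and $z$-marginal $\zeta$ satisfy:
\[
\xi\le(1-f)\alpha|_{D\cap B},\qquad\zeta\le f\alpha|_{D\cap B}.
\]
Define $g$ by $g\alpha:=f\alpha-\zeta+\xi$, so that $0\le g\le1$. We claim that $g\in\mathcal K$.

Since $\xi\succeq\zeta$, we have $g\alpha\succeq f\alpha\succeq\beta|_B$. Next, add together $\hat\pi-\pi$, the $(x,y)$-marginal of $\vartheta-\vartheta'$, and the $(z,y)$-marginal of $\vartheta'$. The sum is an ordered coupling of $(1-f)\alpha-\xi+\zeta=(1-g)\alpha$ and $\beta|_{B^c}$. This proves the claim.

Both $\xi$ and $\zeta$ are concentrated on $B$, and $u(x)>u(z)$ holds $\vartheta'$-a.e. Hence:
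\[
J(g)-J(f)=\int\big(v(x)-v(z)\big)\,d\vartheta'>0,
\]
contradicting maximality.
\end{proof}

\subsection{All digits}

\begin{theorem}\label{thm:map}
Assume the return property relative to $\T$. Let $\mu_0\succeq\mu_1$ with $\mu_0\ll\mm$ and $\mu_1\in\T$. Then there is a Borel map $T$ with $T_\sharp\mu_0=\mu_1$ and $x\succeq T(x)$ for $\mu_0$-a.e.\ $x$. If $\mu_1\ll\mm$, then $T$ may be chosen injective on a set of full $\mu_0$-measure.
\end{theorem}

\begin{proof}
Let $(U_n)_{n\ge0}$ be a countable base of the topology. We construct Borel sets $A_w,B_w$, indexed by finite binary words, so that:
\[
A_\emptyset=B_\emptyset=X,\quad A_w=A_{w0}\sqcup A_{w1},\quad B_w=B_{w0}\sqcup B_{w1},\quad \mu_0|_{A_w}\succeq\mu_1|_{B_w}.
\]
Given $A_w,B_w$ with $|w|=n$, set $B_{w1}:=B_w\cap U_n$, and obtain $A_{w1}$ from Lemma \ref{lem:split}.

These partitions define Borel maps $\kappa_0,\kappa_1:X\to\{0,1\}^\N$. The map $\kappa_1$ is injective. By the Lusin--Souslin theorem, it has a Borel image and a Borel inverse.

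Let $\pi_n$ be the sum over $|w|=n$ of ordered couplings of $\mu_0|_{A_w}$ and $\mu_1|_{B_w}$. Along a subsequence, $\pi_n$ converges weakly to an ordered coupling $\pi$ of $\mu_0,\mu_1$. As the marginals are fixed, $\pi_n(A\times B)\to\pi(A\times B)$ for all Borel sets $A,B$; to see this, approximate $1_A$ in $L^1(\mu_0)$ and $1_B$ in $L^1(\mu_1)$ by continuous functions with values in $[0,1]$.

It follows that $\pi(A_w\times B_w^c)=0$ for every $w$, that is, $\kappa_0(x)=\kappa_1(y)$ for $\pi$-a.e.\ $(x,y)$. Thus $\pi$ is induced by $T:=\kappa_1^{-1}\circ\kappa_0$, extended arbitrarily where it is undefined.

If $\mu_1\ll\mm$, then Lemma \ref{lem:split} also applies to $-u$, with the roles of source and target exchanged. We may then cut the sets $B_w$ by $U_n$ at step $2n$, and the sets $A_w$ by $U_n$ at step $2n+1$. This makes $\kappa_0$ injective as well.
\end{proof}

\subsection{A criterion for the return property}

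Let $\pi$ and $\alpha$ be as in Definition \ref{def:return}, and fix a version of $d\alpha/d\mm$. Call a non-zero $\pi'\le\pi$ \emph{tame} if its first marginal has a bounded density and a compact support contained in $\{d\alpha/d\mm>0\}$. Tame measures exist by inner regularity, and a non-zero restriction of a tame measure is tame.

\begin{lemma}\label{lem:crit}
Let $\pi'\le\pi$ be tame, with marginals $\alpha',\beta'$. Suppose that there are numbers $s_n\to0$ and measures $\vartheta_n$ on $\{x\succeq z\succeq y\}$, with $x$-marginal $\alpha'$ and $y$-marginal $\beta'$, so that:
\begin{enumerate}
\item $0<\sfd(x,z)\le s_n$ holds $\vartheta_n$-a.e.;
\item the $z$-marginals $\zeta_n$ are uniformly absolutely continuous with respect to $\mm$.
\end{enumerate}
Then the conclusion of Definition \ref{def:return} holds for $\pi$.
\end{lemma}

\begin{proof}
Let $S:=\supp\alpha'$. The measure $\zeta_n$ is concentrated on the closed $s_n$-neighborhood $S_n$ of $S$, and $\mm(S_n\setminus S)\to0$. By (2), $\zeta_n(S)>0$ for large $n$. Moreover $\zeta_n|_S\ll\mm|_S\ll\alpha$. Take $\vartheta$ to be the sum of $\vartheta_n$ and the image of $\pi-\pi'$ under $(x,y)\mapsto(x,x,y)$.
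\end{proof}

\part{Interpolation Theory without Non-Branching}

\section{Contraction towards an arbitrary measure}\label{sec:finite}

We will use the following form of Strassen's marriage theorem \cite{Str}. Let $\lambda,\lambda'$ be measures on compact metric spaces $S,S'$, and let $R\subset S\times S'$ be closed. If $\lambda(A)\le\lambda'(R(A))$ for all compact $A\subset S$, then some measure on $R$ has first marginal $\lambda$ and second marginal at most $\lambda'$. This reduces to the case of equal masses by adding to $S$ a point related to all of $S'$.

\begin{proposition}\label{prop:contract}
Let $(X,\sfd)$ be proper, and assume that the inequality \eqref{eq:nd} holds for a given set $U$ and given $c>0$ and $t\in(0,1)$. Let $\mu\le M\mm$ and $\nu$ be probability measures with compact supports in $U$. Then there is a random triple $(x,z,y)$ so that $(x,y)$ is a $W_2$-optimal coupling of $\mu$ and $\nu$, $z$ is a $t$-intermediate point of $x,y$, and:
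\[
\law(z)\le\frac Mc\,\mm .
\]
\end{proposition}

\begin{proof}
All triples under consideration lie in a fixed compact set, and the asserted properties pass to weak limits. We may therefore assume that $\nu=\sum_{j=1}^kw_j\delta_{y_j}$ with $w_j>0$.

\textbf{Step 1.} Let $S:=\supp\mu$. By \eqref{eq:nd} and the marriage theorem, there are Markov kernels $P_j$ so that $P_j(x,\cdot)$ is concentrated on $Z_t(\{x\},y_j)$ for $\mm$-a.e.\ $x\in S$, and:
\begin{equation}\label{eq:kernel}
\int_SP_j(x,\cdot)\,\mm(dx)\le\frac1c\,\mm .
\end{equation}

\textbf{Step 2.} Fix $\delta>0$, and consider on $\R^k$ the function:
\[
g\mapsto\sum_jw_jg_j-\delta\int\log\sum_i e^{(g_i-\sfd^2(x,y_i))/\delta}\,\mu(dx).
\]
It is unchanged when the same constant is added to all $g_j$, and tends to $-\infty$ as $\max g-\min g\to\infty$. Hence it has a maximizer $g$. Define:
\[
p_j(x):=\frac{e^{(g_j-\sfd^2(x,y_j))/\delta}}{\sum_ie^{(g_i-\sfd^2(x,y_i))/\delta}},\qquad
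q_j(z):=\frac{e^{(g_j-\sfd^2(z,y_j)/(1-t))/\delta}}{\sum_ie^{(g_i-\sfd^2(z,y_i)/(1-t))/\delta}} .
\]
The first-order condition reads $\int p_j\,d\mu=w_j$, so $\pi_\delta:=\sum_j(p_j\mu)\otimes\delta_{y_j}$ couples $\mu$ and $\nu$. Since $-\sum_jp_j\log p_j\le\log k$, we have for every $i$:
\[
\sum_jp_j(x)\big(\sfd^2(x,y_j)-g_j\big)\le\sfd^2(x,y_i)-g_i+\delta\log k .
\]
Integrating against an optimal coupling gives $\int\sfd^2d\pi_\delta\le W_2^2(\mu,\nu)+\delta\log k$.

\textbf{Step 3.} Let $z\in Z_t(\{x\},y_j)$. By the triangle and Cauchy--Schwarz inequalities:
\[
\sfd^2(x,y_i)\le\frac{\sfd^2(x,z)}t+\frac{\sfd^2(z,y_i)}{1-t}\qquad\forall i,
\]
with equality for $i=j$. The first term on the right does not depend on $i$, and therefore $p_j(x)\le q_j(z)$.

Draw $(x,y_j)$ from $\pi_\delta$, and then $z$ from $P_j(x,\cdot)$. Using \eqref{eq:kernel} and $\sum_jq_j=1$:
\[
\law(z)=\sum_j\int p_j(x)P_j(x,\cdot)\,\mu(dx)\le M\sum_jq_j\int_SP_j(x,\cdot)\,\mm(dx)\le\frac Mc\,\mm .
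\]
Any weak limit point of these triples as $\delta\to0$ has the required properties.
\end{proof}

\begin{corollary}\label{cor:finite}
A locally non-degenerate space has the return property relative to the class of all measures.
\end{corollary}

\begin{proof}
Let $\pi$ be as in Definition \ref{def:return}, and let $\pi'\le\pi$ be tame. Choose $(x_0,y_0)\in\supp\pi'$ with $x_0\ne y_0$. Let $U,c,t_0$ be given by Definition \ref{def:nd} at $x_0$. Choose $r>0$ so that $\bar B_{4r}(x_0)\subset U$ and $\sfd(x_0,y_0)>5r$.

Replace $\pi'$ by its restriction to $\bar B_r(x_0)\times\bar B_r(y_0)$, and denote its marginals by $\alpha',\beta'$. In what follows we normalize them to have mass one.

Set $h:=u(x_0)-2r$. For $\pi'$-a.e.\ $(x,y)$ we have $u(x)-h\in[r,3r]$ and $u(x)-u(y)>3r$. A geodesic from $x$ to $y$ thus contains a point $y'\in\bar B_{4r}(x_0)$ with $u(y')=h$. Selecting it measurably, we obtain a measure $\nu$ on $\{u=h\}\cap\bar B_{4r}(x_0)$ with $\alpha'\succeq\nu\succeq\beta'$.

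For $x\in\supp\alpha'$ and $y'\in\supp\nu$ we have:
\[
\sfd(x,y')\ge u(x)-h\ge r,
\]
and the first inequality is an equality exactly when $x\succeq y'$. Since $\alpha'\succeq\nu$, it follows that $W_2^2(\alpha',\nu)=\int(u-h)^2d\alpha'$, and that every $W_2$-optimal coupling of $\alpha',\nu$ is ordered.

Apply Proposition \ref{prop:contract} to $\alpha',\nu$ with $t=t_n\to0$, and glue the resulting triples $(x,z,y')$ to an ordered coupling of $\nu,\beta'$. Then $x\succeq z\succeq y$ and $rt_n\le\sfd(x,z)\le3rt_n$. The density of $\law(z)$ is bounded independently of $n$. Lemma \ref{lem:crit} concludes the proof.
\end{proof}

\section{An entropy bootstrap}\label{sec:infinite}

In this section $(X,\sfd,\mm)$ verifies $\CD(K,\infty)$, and $u$ is $1$-Lipschitz.

\subsection{Excess functions}

For $s>0$, define:
\begin{align*}
e(x,y)&:=\sfd(x,y)-\big(u(x)-u(y)\big),\\
e_s(x,y)&:=\frac{\sfd^2(x,y)}{2s}+\frac s2-\big(u(x)-u(y)\big)=e(x,y)+\frac{(\sfd(x,y)-s)^2}{2s}.
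\end{align*}
Then $0\le e\le e_s$, and $e_s(x,y)=0$ exactly when $x\succeq y$ and $\sfd(x,y)=s$. The function $e$ satisfies the triangle inequality. Moreover:
\begin{equation}\label{eq:sub}
e_{s+t}(x,y)\le e_s(x,z)+e_t(z,y),
\end{equation}
with equality when $z$ is an $\frac{s}{s+t}$-intermediate point of $x,y$.

Let $E(\mu,\nu)$ and $E_s(\mu,\nu)$ be the minima of $\int e$ and $\int e_s$ over couplings of $\mu,\nu$. They are attained by the $W_1$-optimal and the $W_2$-optimal couplings, respectively.

\subsection{Main estimate}

\begin{proposition}\label{prop:boot}
Set $\Delta:=1/32$. Let $\alpha\succeq\beta$ be probability measures with bounded densities and compact supports, and assume that:
\[
u(x)-u(y)\in[10,10+\Delta]\qquad\forall x\in\supp\alpha,\ y\in\supp\beta .
\]
Then there exist $a\in[1,2]$ and a probability measure $\sigma$ of finite entropy so that $E_a(\alpha,\sigma)=0$ and $\sigma\succeq\beta$.
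\end{proposition}

\begin{proof}
Let $\nn$ be the probability measure proportional to $e^{-\kappa\sfd^2(o,\cdot)}\mm$, and let $H$ be the relative entropy with respect to $\nn$. It is non-negative and convex, and its sub-level sets are weakly compact. For a random point $z$, we write $H(z):=H(\law z)$. The letter $I$ denotes mutual information.

A \emph{state} is a quadruple $(a,\sigma,\tau,b)$, where $a,b\in[1,2]$ and $\sigma,\tau$ are probability measures with finite second moments. Its \emph{error} and \emph{entropy} are:
\[
\eps:=E_a(\alpha,\sigma)+E(\sigma,\tau)+E_b(\tau,\beta),\qquad F:=\max\{H(\sigma),H(\tau)\}.
\]

Constants $C$ depend only on the space, $\alpha$ and $\beta$. If $\eps\le1$, then $W_2(\alpha,\sigma)\le4$ and $W_2(\tau,\beta)\le4$. Accordingly, all Wasserstein geodesics used below have end-points with second moments at most $C$. For these, \eqref{eq:cd} yields:
\begin{equation}\label{eq:cdH}
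H(\mu_t)\le(1-t)H(\mu_0)+tH(\mu_1)+C .
\end{equation}
We call a random geodesic \emph{good} if it represents a $W_2$-geodesic satisfying \eqref{eq:cdH}, after its time interval is rescaled to $[0,1]$.

\medskip
\textbf{Step 1. For each $n$, there is a state with $\eps\le n^{-2}$ and $F\le\log n+C$.}

Take an ordered coupling of $\alpha,\beta$. Split it into at most $n$ non-zero pieces, on the $j$-th of which $\sfd(x,y)\in[\ell_j,\ell_j+\Delta/n]$ with $\ell_j\ge10$. Let $w_j$ be the masses of the pieces, and $\alpha_j,\beta_j$ their normalized marginals. Then:
\[
E_{\ell_j}(\alpha_j,\beta_j)\le n^{-2},\qquad H(\alpha_j),H(\beta_j)\le\log(1/w_j)+C .
\]
Let $\gamma^j:[0,\ell_j]\to X$ be a good random geodesic from $\alpha_j$ to $\beta_j$. Set:
\[
a=b:=1,\qquad\sigma:=\sum_jw_j\law(\gamma^j_1),\qquad\tau:=\sum_jw_j\law(\gamma^j_{\ell_j-1}).
\]
The equality case of \eqref{eq:sub} gives $\eps\le n^{-2}$. Convexity of $H$ and \eqref{eq:cdH} give $F\le\sum_jw_j\log(1/w_j)+C\le\log n+C$.

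\medskip
In Steps 2--5 we start from a state with $\eps\le1$ and $F<\infty$, and construct a new state satisfying:
\begin{equation}\label{eq:improve}
\eps'\le C\eps,\qquad F'\le\frac F2+C .
\end{equation}

\textbf{Step 2. Timing the middle leg.}

Let $\gamma:[0,a]\to X$ be a good random geodesic from $\alpha$ to $\sigma$, and $\eta:[0,b]\to X$ one from $\beta$ to $\tau$. Glue them so that $(\gamma_a,\eta_b)$ is a $W_1$-optimal coupling. Write:
\[
(x,x',y',y):=(\gamma_0,\gamma_a,\eta_b,\eta_0),\qquad\omega:=e_a(x,x')+e(x',y')+e_b(y',y),
\]
so that $\E\,\omega=\eps$. Set $L:=u(x)-u(y)\in[10,10+\Delta]$ and $R:=L-a-b\in[6,9]$. Then:
\[
\sfd(x',y')-R=\big(a-\sfd(x,x')\big)+\big(b-\sfd(y',y)\big)+e(x,x')+e(x',y')+e(y',y).
\]
Each of the two brackets is at most $2\sqrt\omega$ in absolute value, so $|\sfd(x',y')-R|\le4\sqrt\omega+\omega$. As $\sfd(x,y)\le C$, the triangle inequality also gives $\sfd(x',y')\le C+4\sqrt\omega$. Using the first bound when $\omega\le1$ and the second when $\omega>1$, we get $(\sfd(x',y')-R)^2\le C\omega$. Consequently:
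\begin{equation}\label{eq:three}
\E\big[e_a(x,x')+e_R(x',y')+e_b(y',y)\big]\le C\eps .
\end{equation}

\textbf{Step 3. A random segment of fixed length.}

Let $S$ be uniform on $(0,\Delta)$ and independent of $(\gamma,\eta)$. Set:
\[
\ell:=10-\Delta,\qquad S':=L-\ell-S\in(0,2\Delta),\qquad p:=\gamma_S,\qquad q:=\eta_{S'} .
\]
Since $(a-S)+R+(b-S')=\ell$, it follows from \eqref{eq:sub}, its equality case and \eqref{eq:three} that:
\begin{equation}\label{eq:window}
\E\big[e_S(x,p)+e_\ell(p,q)+e_{S'}(q,y)\big]\le C\eps .
\end{equation}
We claim that:
\begin{equation}\label{eq:G}
H(p),\ H(q),\ I(S;p),\ I(S';q)\ \le\ G:=4\Delta F+C .
\end{equation}

Let $\lambda$ be the uniform distribution on $(0,2\Delta)$. Given $(\gamma,\eta)$, the variable $S'$ is uniform on a sub-interval of length $\Delta$. Hence the law $P$ of $(S',q)$ satisfies $P\le2Q$, where $Q(ds,dz):=\lambda(ds)\law(\eta_s)(dz)$.

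Let $\mathcal H$ denote relative entropy with respect to $\lambda\otimes\nn$. By \eqref{eq:cdH}, $H(\eta_s)\le2\Delta F+C$ for $s\le2\Delta$, and so $\mathcal H(Q)\le2\Delta F+C$. Write $Q=(P+P')/2$ with $P'$ a probability measure. Then:
\[
\mathcal H(P)\le\mathcal H(P)+\mathcal H(P')\le2\mathcal H(Q)+2\log2 .
\]
By the chain rule, $\mathcal H(P)\ge H(q)+I(S';q)$. This proves \eqref{eq:G} for $(S',q)$, and the same argument applies to $(S,p)$.

\medskip
\textbf{Step 4. Re-interpolation.}

Let $\xi:[0,\ell]\to X$ be a good random geodesic from $\law(p)$ to $\law(q)$. We now re-sample the other variables. Given $\xi$, draw $(x,S)$ from its conditional law given $p=\xi_0$, and draw $(y,S')$ from its conditional law given $q=\xi_\ell$.

The laws of $(x,S,p)$ and $(q,S',y)$ are unchanged, and $(\xi_0,\xi_\ell)$ is $W_2$-optimal. As $\ell$ is deterministic, \eqref{eq:window} remains valid with $(p,q)=(\xi_0,\xi_\ell)$.

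For $r\in[1,2]$, define:
\[
\sigma_r:=\law(\xi_{r-S}),\qquad\tau_r:=\law(\xi_{\ell-r+S'}).
\]
For any $a',b'\in[1,2]$, the times $a'-S$ and $\ell-b'+S'$ lie in $(0,\ell)$, in this order. Split $e_\ell(\xi_0,\xi_\ell)$ at these two times, and use \eqref{eq:sub} and $e\le e_s$. It follows from \eqref{eq:window} that the state $(a',\sigma_{a'},\tau_{b'},b')$ has error at most $C\eps$.

\medskip
\textbf{Step 5. Choosing the times.}

The variable $S$ is conditionally independent of $\xi$ given $\xi_0$. By the data processing inequality, $I(S;\xi_t)\le I(S;\xi_0)\le G$ for every $t$. Together with \eqref{eq:cdH} and \eqref{eq:G}, this gives:
\[
\E\,H\big(\law(\xi_t\,|\,S)\big)=H(\xi_t)+I(S;\xi_t)\le2G+C .
\]
Now $\sigma_r$ is the average over $s\sim\law(S)$ of $\law(\xi_{r-s}\,|\,S=s)$. Using the convexity and non-negativity of $H$, and substituting $t=r-s$:
\[
\int_1^2H(\sigma_r)\,dr\le\int_0^2\E\,H\big(\law(\xi_t\,|\,S)\big)\,dt\le4G+C=16\Delta F+C=\frac F2+C .
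\]
Hence $H(\sigma_{a'})\le F/2+C$ for some $a'\in[1,2]$. We choose $b'$ in the same way. This establishes \eqref{eq:improve}.

\medskip
\textbf{Step 6. Conclusion.}

Start from the state of Step 1, and apply \eqref{eq:improve} $k:=\lceil\log_2\log n\rceil$ times. The errors never exceed $C^kn^{-2}$, which tends to $0$ as $n\to\infty$. So the iteration is legitimate for large $n$. It produces states $(a_n,\sigma_n,\tau_n,b_n)$ with errors tending to $0$ and entropies at most $C$.

Along a subsequence, $a_n\to a$ and $\sigma_n\to\sigma$ weakly, with $H(\sigma)\le C$. The second moments are bounded, so the convergence also holds in $W_1$. By lower semi-continuity of $W_2$, we get $E_a(\alpha,\sigma)=0$. Finally:
\[
E(\sigma_n,\beta)\le E(\sigma_n,\tau_n)+E_{b_n}(\tau_n,\beta)\to0 .
\]
Thus $E(\sigma,\beta)=0$, which means that $\sigma\succeq\beta$.
\end{proof}

\begin{corollary}\label{cor:infinite}
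A $\CD(K,\infty)$ space has the return property relative to the class of absolutely continuous measures.
\end{corollary}

\begin{proof}
Let $\pi$ be as in Definition \ref{def:return}, with both marginals absolutely continuous. Choose a tame $\pi'\le\pi$ whose second marginal also has bounded density and compact support. Pick $(x_0,y_0)\in\supp\pi'$ with $x_0\ne y_0$.

Multiplying $\sfd$ and $u$ by the same positive constant only changes $K$, so we may assume that $u(x_0)-u(y_0)=10+\Delta/2$. Restrict $\pi'$ to $\bar B_{\Delta/4}(x_0)\times\bar B_{\Delta/4}(y_0)$. Its normalized marginals $\alpha',\beta'$ satisfy the assumptions of Proposition \ref{prop:boot}, which provides $a$ and $\sigma$.

Let $\gamma:[0,a]\to X$ be a random geodesic from $\alpha'$ to $\sigma$ satisfying \eqref{eq:cd}. Since $E_a(\alpha',\sigma)=0$, almost surely $\gamma$ has unit speed and $\gamma_0\succeq\gamma_s\succeq\gamma_a$ for all $s$. Glue $\gamma$ to an ordered coupling $(\gamma_a,y)$ of $\sigma,\beta'$.

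The laws of $\gamma_s$ live on a fixed bounded set and have uniformly bounded entropy. They are therefore uniformly absolutely continuous with respect to $\mm$. Lemma \ref{lem:crit} applies to the triples $(\gamma_0,\gamma_{1/n},y)$.
\end{proof}

\part{Combining the Ingredients}

\section{Final Results}

\subsection{Proof of the Main Theorem \ref{thm:main}}

Choose a $1$-Lipschitz function $u$ with $\mu_0\succeq\mu_1$. In case (1), Corollary \ref{cor:finite} gives the return property relative to all measures. In case (2), Corollary \ref{cor:infinite} gives it relative to the absolutely continuous ones. In both cases Theorem \ref{thm:map} provides a map $T$ with $T_\sharp\mu_0=\mu_1$ and $x\succeq T(x)$ for $\mu_0$-a.e.\ $x$, injective on a set of full measure if $\mu_1\ll\mm$. The coupling induced by $T$ is ordered, and hence $W_1$-optimal. \qed

\subsection{Gaussian spaces}

\begin{corollary}\label{cor:gauss}
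Let $\mm$ be a centered Gaussian measure on a separable Banach space, and let $\mu_0,\mu_1\ll\mm$ be probability measures with finite first moments. Then Monge's problem for the cost $\|x-y\|$ has a solution which is injective on a set of full $\mu_0$-measure.
\end{corollary}

\begin{proof}
A finite-dimensional normed space with a Gaussian measure verifies $\CD(0,\infty)$. Indeed, the entropy with respect to Lebesgue measure is convex along straight-line Wasserstein geodesics (see the concluding chapter of \cite{Vi}), and the Gaussian potential is convex along straight lines.

The partial sums of the Karhunen--Lo\`eve expansion of $\mm$ give finite-dimensional Gaussian measures converging to $\mm$ in $W_2$. The condition $\CD(0,\infty)$ is stable under such convergence \cite{GMS}, so it holds on $\supp\mm$. Apply case (2) of the Main Theorem.
\end{proof}

\begin{proposition}\label{prop:sharp}
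In case (2) of the Main Theorem, the assumption $\mu_1\ll\mm$ cannot be removed.
\end{proposition}

\begin{proof}
Let $X=\ell^2$, and let $\mm$ be the product of the centered Gaussians with variances $2^{-i}$. As above, this is a $\CD(0,\infty)$ space. Let $D(x):=x/2$, and set:
\[
\mu_0:=\mm,\qquad\mu_1:=\tfrac12\delta_0+\tfrac12D_\sharp\mm .
\]
Then $\mu_0\succeq\mu_1$ for $u(x)=\|x\|$. An optimal map must therefore have the form $T(x)=s(x)x$ with $s(x)\in[0,1]$.

By the law of large numbers, $\frac1n\sum_{i\le n}2^ix_i^2$ tends to $1$ for $\mu_0$-a.e.\ $x$, and to $0$ or $1/4$ for $\mu_1$-a.e.\ $x$. Hence $s\in\{0,1/2\}$ almost everywhere. Setting $A:=\{s=1/2\}$, we get $D_\sharp(\mm|_A)=\frac12D_\sharp\mm$. As $D$ is injective, $1_A=\frac12$ almost everywhere, which is absurd.
\end{proof}

\subsection{Concluding remarks}

\begin{itemize}
\item[-] The Main Theorem is an existence statement for one cost. It does not settle the structural questions about non-Riemannian $\CD(K,N)$ spaces: neither their rectifiability, nor the question from \cite{CMi} of whether the Brunn--Minkowski inequality implies $\CD(K,N)$ on all essentially non-branching spaces.

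\item[-] Lemma \ref{lem:split} exchanges destinations between two sources on the same ray, which costs nothing for the distance. For the quadratic cost this freedom is absent, and by \cite{Ma} the conclusion fails. We do not know whether quadratic optimal maps always exist on branching $\CD(K,N)$ spaces with $\mm=\mathcal H^N$.

\item[-] Proposition \ref{prop:contract} loses nothing in the constant. On any $\MCP(0,N)$ space it gives, for each $t\in(0,1)$, a $t$-intermediate measure of density at most $(1-t)^{-N}\|d\mu/d\mm\|_\infty$ between a compactly supported $\mu$ and an arbitrary compactly supported target. Compare \cite{Ra1} for $\CD$ spaces, and \cite{CMo2} for essentially non-branching ones.

\item[-] The map we construct depends on the chosen base of the topology, and we make no claim about its regularity.
\end{itemize}

\end{document}
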